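\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\KMW}{\mathbf{K}^{\mathrm{MW}}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
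\newcommand{\calC}{\mathcal{C}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tZ}{\widetilde{Z}}

\title[Two equations for local complete intersections]{Two equations for local complete intersections of codimension two in affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every local complete intersection of codimension two in affine $n$-space is a set-theoretic complete intersection, for every $n$ and every field of characteristic zero in which $-1$ is a sum of squares.
In particular, every smooth algebraic subvariety of codimension two in $\mathbb{C}^n$ is the zero set of two polynomials.
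This answers a question of Murthy in codimension two over these fields.
The main step is to cut out the zero section of a rank two vector bundle with vanishing Euler class by two functions.
We obtain these functions from an explicit deformation of a pair that vanishes on a hypersurface, and we use motivic homotopy theory to find a pair to which the deformation applies.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $R=k[x_1,\ldots,x_n]$ be a polynomial ring over a field.
An ideal $I\subseteq R$ of height $c$ is a \emph{local complete intersection} if it is generated by $c$ elements at every prime that contains it.
It is a \emph{set-theoretic complete intersection} if $\sqrt{I}=\sqrt{(f_1,\ldots,f_c)}$ for some $f_1,\ldots,f_c\in R$.
A question that goes back to Murthy asks whether the first property implies the second; see \cite{Murthy} and the survey \cite{Lyubeznik}.

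The answer is positive for curves in $\bbA^3$ by Ferrand and Szpiro \cite{Ferrand,Szpiro}, and for curves in $\bbA^n$ by Mohan Kumar \cite{MohanKumar}.
In positive characteristic, Cowsik and Nori \cite{CowsikNori} showed that no local hypothesis on the curve is needed.
Over $\overline{\mathbb{F}}_p$ the answer is positive for surfaces by Das \cite{Das}, who extended a result of Bloch, Murthy, and Szpiro \cite{BMS}; see also the recent work of Mandal and Zinna \cite{MandalZinna}.
In arbitrary dimension, Boraty\'nski \cite{Boratynski} settled the case in which $I/I^2$ is free.

We recall where the difficulty lies when $c=2$.
By Serre's construction \cite{Serre} and the Quillen--Suslin theorem, it is enough to find a local complete intersection $J$ with $\sqrt{J}=\sqrt{I}$ whose conormal module has trivial determinant.
Ferrand produces such a $J$ from a surjection of $I/I^2$ onto the dual of its determinant.
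On a curve this surjection always exists.
In higher dimension it is obstructed: if $I/I^2\cong L^{-1}\oplus R/I$, its existence forces $2c_1(L)^2=0$.
The present paper gives a construction of $J$ which has no such obstruction.
Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero in which $-1$ is a sum of squares, and let $n\geq 2$.
Every local complete intersection ideal of height two in $k[x_1,\ldots,x_n]$ is a set-theoretic complete intersection.
\end{theorem}

The subscheme may have any dimension, and it may be singular, reducible, or non-reduced.
We deduce Theorem \ref{thm:main} from our second main result, which concerns vector bundles.

\begin{theorem}\label{thm:bundle}
Let $k$ be as in Theorem \ref{thm:main}.
Let $N$ be a vector bundle of rank two on a smooth affine $k$-scheme $Z$ such that
\[
1-[N^\vee]+[\det N^\vee]=0 \quad\text{in } K_0(Z).
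\]
Then there are two regular functions on the total space of $N$ whose common zero set is the disjoint union of the zero section and another closed set.
\end{theorem}

In codimension greater than two we obtain only a partial result, Corollary \ref{cor:higher}.
We do not settle the general question in those codimensions, nor over formally real fields.

We now outline the proof of Theorem \ref{thm:bundle}.
Let $X$ be the total space of $N$, let $y$ be a general form of large degree on $N$, and put $Y=V(y)$.
Both $X\setminus Y$ and $Y^\circ=Y\setminus Z$ are smooth and affine.
Clearing denominators in a unimodular row on $X\setminus Y$ gives a pair $G_0$ of functions with zero set $Y$.
We would like to perturb $G_0$ so that it no longer vanishes on $Y^\circ$.
To this end we construct, along $Y^\circ$, a polynomial family
\[
H(\lambda)=G_0+H_1\lambda+H_2\lambda^2+\cdots
\]
which has no zeros for $\lambda\neq 0$.
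The coefficients $H_i$ have poles along $Z$.
We remove the poles by substituting for $\lambda$ something that is invertible on $Y^\circ$ and vanishes to high order along $Z$.
No function with these properties is available.
There is, however, a tautological line bundle $L$ with a section of this kind, and so we let $\lambda$ take values in a high power of $L$.

This raises two problems.
The first is to construct $H$ when $\lambda$ lies in a non-trivial line bundle.
We solve it in Section \ref{sec:deformation} for line bundles generated by two sections, that is, over the Jouanolou device of $\bbP^1$.
That section uses only elementary algebra.
The second problem is that the pole orders must not grow with the power of $L$.
In Section \ref{sec:bundle} we therefore place all powers of $L$ in one family of finite type, cut out by relations in $K_0$, and construct $H$ once over this family.
The relations make certain obstructions vanish rationally.
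The results on maps to $\SL_2$ in Section \ref{sec:SL2} turn this vanishing into identities between matrices.
Theorem \ref{thm:main} is deduced in Section \ref{sec:stci}.

\section*{List of important notation}

\begin{center}
\begin{tabular}{l|l|l}
Notation & Meaning & Introduced in\\
\hline
$[U,\SL_2]$ & group of $\bbA^1$-homotopy classes & Section \ref{sec:rational}\\
$c$ & homomorphism $[U,\SL_2]\to H^{3,2}(U,\bbQ)$ & Section \ref{sec:rational}\\
$\calJ$, $\calL$ & Jouanolou device of $\bbP^1$ and its line bundle & Section \ref{sec:device}\\
$\calU$, $\delta$ & parameter scheme and its family of pairs & Construction \ref{con:delta}\\
$\calM$ & a morphism $\bbA^r\to\SL_2$ & Proposition \ref{prop:deformation}\\
$X$, $X^\circ$ & total space of $N$, and $X\setminus Z$ & Section \ref{sec:hypersurface}\\
$Y$, $Y^\circ$ & the hypersurface $V(y)$, and $Y\setminus Z$ & Section \ref{sec:hypersurface}\\
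$\tZ$ & the divisor $V(y)\subseteq\bbP(N)$ & Section \ref{sec:hypersurface}\\
$L$, $Q$ & tautological sub- and quotient bundle & Section \ref{sec:hypersurface}\\
$T_1$, $\Lambda$ & family of line bundles containing all $L^n$ & Lemma \ref{lem:family}
\end{tabular}
\end{center}

\section{Maps to $\SL_2$}\label{sec:SL2}

From now on, $k$ is a field of characteristic zero in which $-1$ is a sum of squares.
Smooth schemes are of finite type over $k$.
We write pairs as column vectors, $e_1,e_2$ for the standard basis, and $\det(v,w)$ for the determinant of two pairs.

\subsection{A rational invariant}\label{sec:rational}

For a smooth scheme $U$, let $[U,\SL_2]$ be the group of maps $U\to\SL_2$ in the $\bbA^1$-homotopy category.
If $U$ is affine, this is the group of naive homotopy classes of morphisms \cite[Theorem 4.2.1]{AHW}.
Thus every class is represented by a matrix $M\in\SL_2(\calO(U))$.
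Since homotopies can be multiplied, $M$ is null-homotopic if and only if there is a single $M(\tau)\in\SL_2(\calO(U)[\tau])$ with $M(0)=1$ and $M(1)=M$.
The first column map $\SL_2\to\bbA^2\setminus\{0\}$ is an $\bbA^1$-weak equivalence, so a nowhere vanishing pair of functions on $U$ also has a class in $[U,\SL_2]$.

The motivic cohomology group $H^{3,2}(\SL_2,\bbZ)=H^{3,2}(\bbA^2\setminus\{0\},\bbZ)$ is infinite cyclic, generated by the class $\iota$ with residue $1$ at the origin.
The motive of $\SL_2$ is $\bbZ\oplus\bbZ(2)[3]$, so $\iota$ is primitive.
Hence $a\mapsto a^*\iota$ defines a homomorphism
\[
c\colon [U,\SL_2]\to H^{3,2}(U,\bbQ).
\]
We use the following theorem of Asok, Fasel, and Hopkins \cite[Theorem 5.2.1 and \S4.3]{AFH}: over a field which is not formally real, the map $\iota\colon\SL_2\to K(\bbZ(2),3)$ induces isomorphisms on the sheaves $\pi_i^{\bbA^1}\otimes\bbQ$.

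\begin{proposition}\label{prop:rational}
Let $U$ be a smooth scheme.
\begin{enumerate}
\item Every element of $H^{3,2}(U,\bbQ)$ has a positive multiple in the image of $c$.
\item If $c(a)=c(b)$, then $a^n=b^n$ in $[U,\SL_2]$ for some $n\geq 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the homotopy colimit of $\SL_2\to\SL_2\to\cdots$, where the maps are $M\mapsto M^2$, $M\mapsto M^3$, and so on.
The space $\SL_2$ is $\bbA^1$-connected, and the $n$-th power map induces multiplication by $n$ on its homotopy sheaves.
The colimit therefore has homotopy sheaves $\pi_i^{\bbA^1}(\SL_2)\otimes\bbQ$.
The $n$-th power map pulls $\iota$ back to $n\iota$, so $\iota$ induces a map from the colimit to $K(\bbQ(2),3)$.
This map is an equivalence by the theorem just quoted.
Since $U$ is a compact object, $H^{3,2}(U,\bbQ)$ is the colimit of the sets $[U,\SL_2]$ along the power maps.
Both assertions follow.
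\end{proof}

\subsection{Power maps}

We need two other descriptions of powers in $[U,\SL_2]$.
As $k$ is not formally real, there is an integer $m_0\geq 1$ with $m_0\langle -1\rangle=m_0$ in $\GW(k)$.

\begin{definition}
A positive integer is \emph{admissible} if it is divisible by $4m_0$.
\end{definition}

For admissible $n$, the element $n_\epsilon=\sum_{i=0}^{n-1}\langle(-1)^i\rangle$ of $\GW(k)$ equals $n$.

\begin{lemma}\label{lem:powers}
Let $U$ be smooth and let $n$ be admissible.
\begin{enumerate}
\item If a nowhere vanishing pair $(f_1,f_2)$ on $U$ has class $a$, then $(f_1^n,f_2^n)$ has class $a^{n^2}$.
\item If $\varphi\colon U\times\Gm\to\SL_2$ satisfies $\varphi(u,1)=1$, then $\varphi(u,t^n)$ and $\varphi(u,t)^n$ have the same class in $[U\times\Gm,\SL_2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Self-maps of $\bbA^2\setminus\{0\}\simeq S^1\wedge\Gm\wedge\Gm$ are classified by their degree in $\GW(k)$ \cite[Corollary 6.43]{Morel}.
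The map $(x_1^n,x_2^n)$ has degree $n_\epsilon^2=n^2$, and so does the $n^2$-th power map of $\SL_2$.
This proves (1).

For (2), recall that $\SL_2$ is the loop space of $B\SL_2$ in the $\bbA^1$-homotopy category \cite[Theorem 6.46]{Morel}.
So $\varphi$ corresponds to a pointed map $S^1\wedge\Gm\wedge U_+\to B\SL_2$, and products correspond to sums formed with $S^1$.
It suffices to show that the suspension of $t\mapsto t^n$ is $n$ times the identity of $S^1\wedge\Gm$.

Let $\mathbf{F}=\pi_1^{\bbA^1}(S^1\wedge\Gm)$.
The group of pointed self-maps of $S^1\wedge\Gm$ is the group of pointed morphisms of sheaves $\Gm\to\mathbf{F}$.
By \cite[\S7.3]{Morel}, the sheaf $\mathbf{F}$ is a central extension of $\Gm$ by $\KMW_2$, and the identity map corresponds to a section $\theta$ of this extension.
We have to show that $\theta(t^n)=\theta(t)^n$.

The cocycle $\theta(st)\theta(t)^{-1}\theta(s)^{-1}$ is a pointed morphism $\Gm\wedge\Gm\to\KMW_2$.
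By \cite[Theorem 3.37]{Morel} it equals $\beta[s][t]$ for some $\beta\in\GW(k)$.
We use the relations $[t^i]=i_\epsilon[t]$ and $[t][t]=[t][-1]$ of \cite[\S3.1]{Morel}.
They give
\[
\theta(t^n)\theta(t)^{-n}=\beta\sum_{i=1}^{n-1}[t^i][t]=\beta[t]\sum_{i=1}^{n-1}[(-1)^i]=\tfrac{n}{2}\,\beta[t][-1].
\]
From $2_\epsilon[-1]=[1]=0$ we get $2m_0[-1]=m_0\cdot 2_\epsilon[-1]=0$.
Hence the right-hand side vanishes.
\end{proof}

\subsection{Line bundles with two generators}

\begin{proposition}\label{prop:two_generators}
Let $\Lambda$ be a line bundle on a smooth affine scheme $U$ with $c_1(\Lambda)^2=0$ in $\CH^2(U)\otimes\bbQ$.
Then some positive power of $\Lambda$ is generated by two sections.
\end{proposition}

\begin{proof}
We show that $E_n=\Lambda^n\oplus\Lambda^{-n}$ is trivial for some $n\geq 1$.
Choose functions $s_i$ with sum $1$ such that $\Lambda$ is trivial on each $D(s_i)$.
We prove the claim on $D(s_1+\cdots+s_j)$ by induction on $j$.
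This reduces us to the case in which $U$ is the union of two principal open sets $U'$ and $U''$, the bundle $E_n$ has a nowhere vanishing section $v$ on $U'$, and $\Lambda$ is trivialized on $U''$.
On $U'\cap U''$ the section $v$ is a pair of functions, and so it has a class $c(v)$ there.

The class $c_2(E_n)$ vanishes rationally.
By the Gysin sequence, the complement of the zero section in $E_n$ carries a class $\iota'\in H^{3,2}(-,\bbQ)$ with residue $1$.
Over $U''$ the difference $\iota-\iota'$ has residue zero, so it comes from a class $\alpha''$ on $U''$.
With $\alpha'=v^*\iota'\in H^{3,2}(U',\bbQ)$ we obtain
\[
c(v)=\alpha'+\alpha''\quad\text{on } U'\cap U''.
\]

For admissible $l$, raising both components of $v$ to the $l$-th power gives a nowhere vanishing section $v^{(l)}$ of $E_{nl}$.
By Lemma \ref{lem:powers}(1) this multiplies $c(v)$ by $l^2$.
By Proposition \ref{prop:rational}(1) we may therefore assume that $\alpha'=c(M')$ and $\alpha''=c(M'')$ for matrices $M'$ on $U'$ and $M''$ on $U''$.
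Complete $v$ to a frame of determinant one, multiply this frame on the right by $(M')^{-1}$, and let $v'$ be the first vector of the result.
Let $v''=M''e_1$.
Then $c(v')=c(v'')$ on $U'\cap U''$.

By Proposition \ref{prop:rational}(2) and Lemma \ref{lem:powers}(1), the sections $v'^{(l)}$ and $v''^{(l)}$ are homotopic on $U'\cap U''$ for some admissible $l$.
Complete them to frames of $E_{nl}$ of determinant one on $U'$ and $U''$.
The transition matrix is null-homotopic.
By Quillen's splitting lemma \cite{Quillen} it is a product of a matrix on $U'$ and a matrix on $U''$.
Hence $E_{nl}$ is trivial.
\end{proof}

\subsection{Extending null-homotopic maps to affine space}

A null-homotopic matrix in $\SL_2$ need not be a product of elementary matrices.
The next result serves as a substitute.
Its proof adapts arguments of Quillen \cite{Quillen}, Suslin \cite{Suslin77}, Lindel \cite{Lindel}, and Vorst \cite{Vorst}.

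\begin{proposition}\label{prop:extension}
Let $U\subseteq\bbA^r$ be a smooth closed subscheme.
Every null-homotopic morphism $U\to\SL_2$ extends to a morphism $\bbA^r\to\SL_2$.
\end{proposition}

\begin{proof}
Let $M(\tau)\in\SL_2(\calO(U)[\tau])$ satisfy $M(0)=1$.
We have to extend $M(1)$.

We first show that, for each closed point $x\in U$, the matrix $M(\tau)$ lifts from $O=\calO_{U,x}$ to $\calO_{\bbA^r,x}$.
Call a matrix of the form $1+\beta w w^\perp$, where $w^\perp=(-w_2,w_1)$, a \emph{transvection}; the vector $w$ is arbitrary.
A transvection lifts along any surjection of rings, because we can lift $\beta$ and $w$.

By the Euclidean algorithm over the fraction field of $O$, the matrix $M(\tau)$ is a product of elementary matrices over $O_f[\tau]$ for some $f\neq 0$.
If $f$ is a unit we are done.
Otherwise we apply Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK}.
It gives a local subring $O_0\subseteq O$, which is a local ring of an affine space over $k$ and is dominated by $O$, such that, after multiplying $f$ by a unit, we have $f\in O_0$ and $O_0/f\cong O/f$.
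It follows that
\[
O_f=(O_0)_f+f^jO\ \text{ for all } j,\qquad O\cap (O_0)_f=O_0.
\]

We claim that every product of elementary matrices over $O_f[\tau]$ has the form $PE$, where $P$ is a product of transvections over $O[\tau]$ and $E\in\SL_2((O_0)_f[\tau])$.
Indeed, let $e(b)$ be elementary and write $b=b_0+f^jb_1$ with $b_0\in (O_0)_f[\tau]$ and $b_1\in O[\tau]$.
Then
\[
PE\,e(b)=P\cdot\bigl(E\,e(f^jb_1)E^{-1}\bigr)\cdot E\,e(b_0).
\]
The middle factor is $1\pm f^jb_1ww^\perp$ for a column $w$ of $E$, and this is a transvection over $O[\tau]$ when $j$ is large.
The claim follows by induction.

Thus $M(\tau)=PE$.
The matrix $E=P^{-1}M(\tau)$ has entries in $O_0[\tau]$.
The inclusion $O_0\to O$ lifts to $\calO_{\bbA^r,x}$, since we may lift the coordinate functions.
Hence $E$ lifts, and so does $M(\tau)$.

We now have functions $s_i$ generating the unit ideal of $\calO(\bbA^r)$, and matrices $M_i(\tau)$ over $D(s_i)$ which extend $M(\tau)$.
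Near points outside $U$ we take the identity matrix.
For large $j$ the matrix
\[
C_i(\tau,\sigma)=M_i(\tau+s_i^j\sigma)M_i(\tau)^{-1}
\]
has entries in $\calO(\bbA^r)[\tau,\sigma]$ and is congruent to $1$ modulo $s_i$.
On $U$ it equals $M(\tau+s_i^j\sigma)M(\tau)^{-1}$, because this holds on $D(s_i)$ and on $V(s_i)$, and $U$ is reduced.
Write $1=\sum_i\sigma_is_i^j$ and put $\tau_i=\sum_{l<i}\sigma_ls_l^j$.
The product of the matrices $C_i(\tau_i,\sigma_i)$, taken in decreasing order of $i$, restricts to $M(1)M(0)^{-1}=M(1)$.
\end{proof}

\section{A deformation with parameter in a line bundle}\label{sec:deformation}

\subsection{The Jouanolou device and a family of pairs}\label{sec:device}

Let $\calJ$ be the Jouanolou device of $\bbP^1$, that is, the smooth affine surface of idempotent $(2\times2)$-matrices of rank one.
The image $\calL$ of the universal idempotent generates $\Pic(\calJ)\cong\bbZ$; see \cite[\S2]{BHQW}.
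A line bundle on an affine scheme is generated by two sections if and only if it is a pullback of $\calL$.

\begin{lemma}\label{lem:frames}
If $i+j=i'+j'$, then $\calL^i\oplus\calL^j\cong\calL^{i'}\oplus\calL^{j'}$.
In particular, every power of $\calL$ is generated by two sections.
\end{lemma}

\begin{proof}
There are sections $s_1,s_2$ of $\calL$ and $t_1,t_2$ of $\calL^{-1}$ with $s_1t_1+s_2t_2=1$.
Take a power of $s_1$ or $t_1$ in $\calL^i$, and a power of $s_2$ or $t_2$ in $\calL^j$.
These have no common zero, so $\calL^i\oplus\calL^j\cong\calO\oplus\calL^{i+j}$.
\end{proof}

\begin{construction}\label{con:delta}
Let $F_1,F_2,E_1,E_2$ be the pullbacks of $\calL$ along the four projections $\calJ^4\to\calJ$.
Let $\calU\to\calJ^4$ be the scheme of triples of isomorphisms
\[
\calO\oplus(F_1\otimes F_2)\xrightarrow{\gamma_0}F_1\oplus F_2\xrightarrow{\gamma_1}E_1\oplus E_2,
\qquad E_1^3\oplus E_2^4\xrightarrow{\gamma_2}\calO^2 .
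\]
It is smooth and affine.
With $t$ the coordinate of $\bbA^1$, put
\[
(\alpha_1,\alpha_2)=\gamma_0(1,0),\qquad(\chi_1,\chi_2)=\gamma_1(\alpha_1,t\alpha_2),\qquad
\delta=\gamma_2(\chi_1^3,\chi_2^4).
\]
Then $\delta=\delta(u,t)$ is a pair of functions on $\calU\times\bbA^1$ which has no zeros on $\calU\times\Gm$.
\end{construction}

Fix $r\geq 1$.
Let $B=\calJ\times\bbA^1\times\bbA^r$, with coordinates $y$ on $\bbA^1$ and $\zeta$ on $\bbA^r$.
Let $\calX\to B$ be the total space of $\calL^{24}$, and let $\lambda$ be the tautological section of $\calL^{24}$ on $\calX$.
We identify $B$ with the zero section.
We write $\fb\subseteq\calO(\calX)$ for its ideal, and we put $\fa=\fb+(y)$.
The goal of this section is the following result.

\begin{proposition}\label{prop:deformation}
Let $\calM\colon\bbA^r\to\SL_2$ be a morphism, and let $b\geq0$ and $g\geq1$ be integers.
For arbitrarily large integers $K$ there are a morphism $\omega\colon\calJ\to\calU$ and a pair $H\in\calO(\calX)^2$ with zero set $V(\fa)$ such that
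\[
H|_B=y^K\,\calM(\zeta/y^b)\,\delta(\omega,y^g).
\]
\end{proposition}

The morphism $\omega$ depends on all of the data.
It is essential that $\calU$ and $\delta$ do not, because $\calM$ will later be chosen in terms of $\delta$.

In this section a pair $\Phi$ may have both of its components in a power of $\calL$.
We write $(\Phi)\subseteq\calO(\calX)$ for the ideal of its zero scheme.
We say that a section of a line bundle lies in an ideal if it does so in local trivializations.

\subsection{Binary forms with prescribed values}

\begin{lemma}\label{lem:relative}
There are an integer $n_0\geq1$ and a morphism $\calC\colon\bbA^s\to\SL_2$ with the following property.
Let $A$ be a $k$-algebra, let $\lambda_1,\lambda_2\in A$, and let $z_1,z_2\in A^r$ be congruent modulo $(\lambda_1^{n_0},\lambda_2^{n_0})$.
Then there is a $v\in A^s$, with entries in $(\lambda_1,\lambda_2)$, such that
\[
\calM(z_2)=\calM(z_1)\,\calC(v).
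\]
Moreover, we may assume that $\calC e_2$ has total degree $e\geq3$.
\end{lemma}

\begin{proof}
The polynomial matrix $\calM(z)^{-1}\calM(z+\sigma)$ equals $1$ at $\sigma=0$.
Let $n_0$ be a positive upper bound for its total degree in $(z,\sigma)$, and replace $\sigma$ by $t^{n_0}\sigma$.
Every non-constant monomial then becomes a monomial in $t$, $tz$, and $t\sigma$.
Thus
\[
\calM(z)^{-1}\calM(z+t^{n_0}\sigma)=\calC_0(t,tz,t\sigma)
\]
for a polynomial matrix $\calC_0$ with $\calC_0(0)=1$.
Its determinant is $1$, since the map $(t,z,\sigma)\mapsto(t,tz,t\sigma)$ is dominant.
Let $\calC$ be the product of two copies of $\calC_0$ in disjoint sets of variables.
Writing $z_2=z_1+\lambda_1^{n_0}\sigma_1+\lambda_2^{n_0}\sigma_2$ and applying the identity twice gives $v$.

For the last assertion, add a variable $v_0$ and multiply $\calC$ on the left by the upper triangular elementary matrix with entry $v_0^j$, for large $j$.
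We set $v_0=0$ in $v$.
\end{proof}

The next construction attaches to $\calC$ a family of pointed rational functions, as in \cite{Cazanave}, whose value at $0$ is $\calC e_2$.

\begin{construction}\label{con:theta}
Choose $\varepsilon\in k^s$ at which the homogeneous part of degree $e$ of $\calC e_2$ is non-zero.
Put
\[
\Theta(v;\mu_1,\mu_2)=\mu_2^e\;\calC\!\left(v+\frac{\mu_1}{\mu_2}\,\varepsilon\right)e_2=\sum_{i=0}^e\Theta_i(v)\,\mu_1^{e-i}\mu_2^i .
\]
This is a pair of binary forms over $k[v]$.
The coefficient $\Theta_0$ is a non-zero constant vector, and $\Theta_e=\calC(v)e_2$.
The pair does not vanish when $\mu_2\neq 0$, since $\calC$ is invertible, and it equals $\mu_1^e\Theta_0$ when $\mu_2=0$.
Its resultant is therefore a unit.
Hence every monomial of degree $2e-1$ in $\mu_1,\mu_2$ lies in the ideal of $k[v,\mu_1,\mu_2]$ generated by the components of $\Theta$.
\end{construction}

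\subsection{A pair with values in a line bundle}

We first realize the matrix $\calM_0=\calM(\zeta/y^b)$ by a pair with values in a positive power of $\calL$.

\begin{lemma}\label{lem:Phi}
Let $p$ be sufficiently large and put $q=pe$.
There is a pair $\Phi$ of sections of $\calL^{12q}$ on $\calX$ such that
\[
\fa^{4q+2p}\subseteq(\Phi)\subseteq\fa\qquad\text{and}\qquad\Phi|_B=y^q\calM_0\,w,
\]
where $w$ is a nowhere vanishing pair of sections of $\calL^{12q}$ on $\calJ$.
\end{lemma}

\begin{proof}
Let $(\ell_1,\ell_2)$ be the image of $(\lambda,y)$ under an isomorphism $\calL^{24}\oplus\calO\cong\calL^{12}\oplus\calL^{12}$ on $\calJ$.
Then $\ell_1$ and $\ell_2$ generate $\fa$.
We have $\ell_i|_B=a_iy$, where $a_1,a_2$ are sections on $\calJ$ with no common zero.
Neither $a_i$ is identically zero, since $\calL^{12}$ is non-trivial.

Let $U_i\subseteq\calX$ be the affine open set where $\ell_i\neq0$, and let $U_{12}=U_1\cap U_2$.
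On $U_i$ the function $y$ is invertible modulo $\fb$.
We can therefore choose $z_i\in\calO(U_i)^r$ with
\[
y^bz_i\equiv\zeta\pmod{\fb^{2n_0}}.
\]
By Lemma \ref{lem:frames} the ideal $\fb$ is generated by two functions $\lambda_1,\lambda_2$.
On $U_{12}$ we have $z_1\equiv z_2$ modulo $\fb^{2n_0}\subseteq(\lambda_1^{n_0},\lambda_2^{n_0})$.
Let $v\in\calO(U_{12})^s$ be given by Lemma \ref{lem:relative}, and put $P_i=\calM(z_1)\Theta_i(v)$ for $0\leq i\leq e$.
These pairs are regular on $U_{12}$ and do not depend on $p$.
The two extreme ones,
\[
P_0=\calM(z_1)\Theta_0\qquad\text{and}\qquad P_e=\calM(z_2)e_2,
\]
are regular and nowhere vanishing on $U_1$ and $U_2$, respectively.

Put $\mu_i=\ell_i^p$ and define
\[
\Phi=\calM(z_1)\,\Theta(v;\mu_1,\mu_2)=\sum_{i=0}^eP_i\,\mu_1^{e-i}\mu_2^i .
\]
For large $p$ every term is regular on $\calX$.
Moreover, the terms with $i<e$ are divisible by $\ell_1$, and those with $i>0$ are divisible by $\ell_2$.
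Hence $(\Phi)\subseteq\fa$.
On the dense open subset $B\cap U_{12}$ of $B$ we have $v=0$ and $z_1=\zeta/y^b$.
This gives the formula for $\Phi|_B$, with $w=\Theta(0;a_1^p,a_2^p)$.

It remains to prove the first inclusion.
Clear denominators in the relations of Construction \ref{con:theta}.
We find an integer $j$, independent of $p$, such that
\begin{equation}\label{eq:monomials}
(\ell_1\ell_2)^j\mu_1^{i}\mu_2^{2e-1-i}\in(\Phi)\qquad\text{for }0\leq i\leq 2e-1 .
\end{equation}
Choose a row $\pi$ over $\calO(U_1)$ with $\pi P_0=1$.
Enlarge $j$ so that $\ell_1^j\pi$ and all $(\ell_1\ell_2)^j\pi P_i$ are regular on $\calX$, and take $p\geq 2j$.
In the identity
\[
\mu_1^{e+1}\pi\,\Phi=\mu_1^{2e+1}+\sum_{i=1}^e(\mu_1\mu_2\,\pi P_i)\,\mu_1^{2e-i}\mu_2^{i-1}
\]
the left-hand side lies in $(\Phi)$, and so does the sum, by \eqref{eq:monomials}.
Thus $\ell_1^{p(2e+1)}\in(\Phi)$.
The same argument with $P_e$ gives $\ell_2^{p(2e+1)}\in(\Phi)$.
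Since $2p(2e+1)=4q+2p$, the inclusion follows.
\end{proof}

\subsection{Removing the twist}

To turn $\Phi$ into a pair of functions, we combine it with a second pair that vanishes to much higher order.
The second pair consists of unequal powers of two linear forms, as in Ferrand's doubling \cite{Ferrand}.
The way we combine them is modelled on the matrix description of Cazanave's sum of rational functions \cite[\S3]{Cazanave}.

\begin{proof}[Proof of Proposition \ref{prop:deformation}]
Take $p$ as in Lemma \ref{lem:Phi}, divisible by $g$, and so large that $y^p\calM_0$ is regular on $B$.
Put $j=-49q/g$, and let $(m_1,m_2)$ be the image of $(\lambda,y)$ under an isomorphism $\calL^{24}\oplus\calO\cong\calL^{24-j}\oplus\calL^j$ on $\calJ$.
Then $(m_1^{2q},m_2^{2q+g})$ is a section of $F_1\oplus F_2$, where
\[
F_1=\calL^{2q(24-j)},\qquad F_2=\calL^{(2q+g)j}.
\]
The two exponents add up to $48q+gj=-q$.
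Put $E_1=\calL^{-4q}$ and $E_2=\calL^{3q}$.
By Lemma \ref{lem:frames} there is an isomorphism $\gamma_1\colon F_1\oplus F_2\to E_1\oplus E_2$ on $\calJ$.
Define
\[
(\psi_1,\psi_2)=\gamma_1(m_1^{2q},m_2^{2q+g}).
\]
The sections $\psi_i$ lie in $\fa^{2q}$, and their common zero set is $V(\fa)$.
Write $m_i|_B=b_iy$ and put $(\alpha_1,\alpha_2)=(b_1^{2q},b_2^{2q+g})$.
This is a nowhere vanishing section of $F_1\oplus F_2$ on $\calJ$, and
\[
\psi_i|_B=y^{2q}\chi_i,\qquad\text{where }(\chi_1,\chi_2)=\gamma_1(\alpha_1,y^g\alpha_2).
\]

By Lemma \ref{lem:Phi} we have $\psi_2^3\in\fa^{6q}\subseteq\fa^{2q-2p}\cdot(\Phi)$.
Since $e\geq3$, we have $2q-2p\geq q+p$.
Hence there is a pair $C$ of sections of $\calL^{-3q}$, with components in $\fa^{q+p}$, such that
\[
\det(\Phi,C)=\psi_2^3 .
\]

We now normalize $C|_B$.
Choose a pair $w'$ of sections of $\calL^{-12q}$ on $\calJ$ with $\det(w,w')=1$.
After inverting $y$ on $B$, we can expand $C|_B$ in the basis $\Phi|_B$, $\calM_0w'$.
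The result is
\[
C|_B=h\,\Phi|_B+y^{5q}\chi_2^3\,\calM_0w',\qquad h=y^{-q}\det(C|_B,\calM_0w').
\]
The pair $C|_B$ is divisible by $y^{q+p}$, so $h$ is a regular section of $\calL^{-15q}$ on $B$.
We pull $h$ back to $\calX$ and replace $C$ by $C-h\Phi$.
This does not change $\det(\Phi,C)$, and now $C|_B=y^{5q}\chi_2^3\calM_0w'$.

Finally, put
\[
H=\psi_1^3\,\Phi+\psi_2\,C .
\]
Both summands are pairs of functions, and both vanish on $V(\fa)$.
We have $\det(\Phi,H)=\psi_2^4$.
At a zero of $H$ we thus have $\psi_2=0$, and then $\psi_1=0$ or $\Phi=0$.
In either case the point lies in $V(\fa)$.
On $B$ we find
\[
H|_B=y^{7q}\,\calM_0\,(\chi_1^3w+\chi_2^4w').
\]

The pairs $w,w'$ are the columns of an isomorphism $\gamma_2\colon E_1^3\oplus E_2^4\to\calO^2$.
As $\calJ$ is affine, $(\alpha_1,\alpha_2)$ is the first column of an isomorphism $\gamma_0$.
By Lemma \ref{lem:frames}, each of $F_1,F_2,E_1,E_2$ is the pullback of $\calL$ along a morphism $\calJ\to\calJ$.
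Together these data define $\omega\colon\calJ\to\calU$ with $\delta(\omega,y^g)=\chi_1^3w+\chi_2^4w'$.
This proves the proposition with $K=7q$.
\end{proof}

\section{The zero section of a rank two bundle}\label{sec:bundle}

In this section we prove Theorem \ref{thm:bundle}.
We fix $Z$ and $N$ as in the theorem, and we put $m=\dim Z$.

\subsection{An auxiliary hypersurface}\label{sec:hypersurface}

Let $A=\bigoplus_{i\geq0}A_i=\Sym N^\vee$ and $X=\Spec A$.
We identify $Z$ with the zero section, whose ideal is $A_+$, and we note that $A_+^i=\bigoplus_{j\geq i}A_j$.
The scheme $X^\circ=X\setminus Z$ is a $\Gm$-torsor over $\bbP(N)=\Proj A$.
Let $L=\calO(-1)\subseteq N$ and $Q=N/L$.
The pullback of $L$ to $X^\circ$ has a tautological nowhere vanishing section.
The hypothesis of Theorem \ref{thm:bundle} gives
\begin{equation}\label{eq:euler}
([L]-1)([Q]-1)=0\quad\text{in }K_0(\bbP(N)).
\end{equation}

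Fix $d>m$, and let $y$ be a general element of a finite-dimensional $k$-subspace which generates the $\calO(Z)$-module $A_d$.
The rank of $A_d$ exceeds $m$, so $y$ does not vanish identically on any fibre of $N$.
The divisor $\tZ=V(y)\subseteq\bbP(N)$ is therefore finite and flat over $Z$.
It is smooth by Bertini's theorem.
Let $Y=V(y)\subseteq X$.
Then $Y^\circ=Y\setminus Z$ is a $\Gm$-torsor over $\tZ$, so it is smooth and affine.

For $j\geq1$, let $\tZ^{(j)}\subseteq\bbP(N)$ and $Y^{\circ(j)}\subseteq X^\circ$ be the subschemes defined by $y^j$.
They are affine, and
\[
\calO(Y^{\circ(j)})=\bigoplus_{i\in\bbZ}H^0\bigl(\tZ^{(j)},\calO(i)\bigr).
\]

\begin{lemma}\label{lem:graded}
The graded map $A/(y^j)\to\calO(Y^{\circ(j)})$ is injective, and it is bijective in degrees $\geq jd$.
\end{lemma}

\begin{proof}
Take cohomology of $0\to\calO(i-jd)\to\calO(i)\to\calO_{\tZ^{(j)}}(i)\to0$ on the $\bbP^1$-bundle $\bbP(N)$.
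\end{proof}

A subscript $T$ will denote base change along a morphism $T\to Z$.

\subsection{A family containing all powers of $L$}

\begin{lemma}\label{lem:family}
There are a smooth affine morphism $T_1\to Z$ and a line bundle $\Lambda$ on $\tZ_{T_1}$ with the following properties.
\begin{enumerate}
\item For every $n\in\bbZ$, some section of $T_1\to Z$ pulls $\Lambda$ back to $L^n$.
\item The push-forward of $c_1(\Lambda)$ along $Y^\circ_{T_1}\to X^\circ_{T_1}$ vanishes in $\CH^2(X^\circ_{T_1})\otimes\bbQ$.
\item There are $D\geq1$ and a morphism $\vartheta\colon Y^\circ_{T_1}\to\calJ$ with $\vartheta^*\calL\cong\Lambda^D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T'\to\tZ$ be the smooth affine scheme which parametrizes the following data:
an idempotent matrix of size $m+1$ and rank one, with image $\Lambda$;
an idempotent matrix of size $2m+1$ and rank $m+1$, with image $P$;
and isomorphisms
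\begin{align*}
(\Lambda\otimes Q)\oplus\calO^{\oplus(m+1)}&\cong\Lambda\oplus Q\oplus\calO^{\oplus m},\\
\Lambda^{2}\oplus\calO\oplus P\oplus L^{\oplus(m+1)}&\cong\Lambda^{\oplus2}\oplus(L\otimes P)\oplus\calO^{\oplus(m+1)}.
\end{align*}
In $K_0$ these isomorphisms give
\begin{equation}\label{eq:relations}
([\Lambda]-1)([Q]-1)=0,\qquad([\Lambda]-1)^2=([L]-1)([P]-m-1).
\end{equation}
Let $T_1$ be the Weil restriction of $T'$ along $\tZ\to Z$.
It is smooth and affine over $Z$ \cite[\S7.6]{BLR}.
We pull back the universal data to $\tZ_{T_1}$.

A section of $T_1\to Z$ is a set of such data on $\tZ$.
Take $\Lambda=L^n$.
The element $[L^n]-1$ is a multiple of $[L]-1$.
Hence the first relation in \eqref{eq:relations} follows from \eqref{eq:euler}, and $([L^n]-1)^2=([L]-1)\beta$ for a class $\beta$ of rank zero.
Since $\dim\tZ=m$, Serre's splitting theorem gives $\beta=[P]-m-1$ for a bundle $P$ of rank $m+1$.
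By Forster's bound \cite{Forster}, the bundles $\Lambda$ and $P$ are generated by $m+1$ and $2m+1$ sections.
The two required isomorphisms are between stably isomorphic bundles of rank greater than $m$, so they exist by Bass's cancellation theorem \cite{Bass}.
This proves (1).

Applying the Chern character to the first relation gives $c_1(\Lambda)c_1(Q)=0$ in $\CH^2(\tZ_{T_1})\otimes\bbQ$.
Write the push-forward of $c_1(\Lambda)$ to $\bbP(N)_{T_1}$ as $a_2+a_1c_1(L)$, with $a_i\in\CH^i(T_1)\otimes\bbQ$.
Multiply by $c_1(Q)$ and push forward to $T_1$.
The class $c_1(Q)$ has fibre degree one, and $c_1(L)c_1(Q)=c_2(N)$ pushes forward to zero.
We conclude that $a_2=0$.
As $L$ is trivial on $X^\circ_{T_1}$, this proves (2).

The bundle $L$ is also trivial on $Y^\circ_{T_1}$.
The second relation therefore shows that $c_1(\Lambda)^2$ vanishes rationally there, and (3) follows from Proposition \ref{prop:two_generators}.
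\end{proof}

\subsection{A pair which can be deformed}

We need an affine substitute for a neighborhood of $Y^\circ_{T_1}$.
By Jouanolou's trick, choose a vector bundle torsor $V_0\to X^\circ_{T_1}$ with $V_0$ affine.
Over the affine scheme $Y^\circ_{T_1}$ this torsor has a section.
A vector bundle on a closed subscheme of an affine scheme extends to an affine \'etale neighborhood of that subscheme \cite[Tag 07M5]{Stacks}.
We apply this to the pullback of $\Lambda$ to $\{y=0\}\subseteq V_0$.
We obtain an affine scheme $V$, a smooth morphism $V\to X^\circ_{T_1}$, a section
\[
\sigma\colon Y^\circ_{T_1}\to V
\]
over $Y^\circ_{T_1}$, and a line bundle on $V$ which agrees with the pullback of $\Lambda$ on $\{y=0\}$.
We denote this line bundle by $\Lambda$ as well.

For $\nu\in\bbZ$, let $W_\nu\to V\times\calJ$ be the $\Gm$-torsor of isomorphisms $\calL^\nu\cong\Lambda$.

\begin{proposition}\label{prop:G0}
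There are an integer $\nu$, a pair $G_0$ of functions on $X_{T_1}$ with zero set $Y_{T_1}$, and a pair $H'$ of functions on the total space of $\calL^{24}$ over $W_\nu$, such that $H'$ has zero set $\{\lambda=y=0\}$ and $H'|_{\lambda=0}$ is the pullback of $G_0$.
\end{proposition}

\begin{proof}
Complete $\delta$ to a morphism $\widehat\delta\colon\calU\times\Gm\to\SL_2$ with first column $\delta$, and put
\[
\varphi(u,t)=\widehat\delta(u,1)^{-1}\,\widehat\delta(u,t).
\]
The residue of $\varphi^*\iota$ along $t=0$ lies in $H^{2,1}(\calU,\bbZ)=\Pic(\calU)$.
Let $\rho$ be a line bundle representing it.
By Lemma \ref{lem:family}(2) and the Gysin sequence of $Y^\circ_{T_1}\subseteq X^\circ_{T_1}$, there is a class
\[
\xi\in H^{3,2}(X_{T_1}\setminus Y_{T_1},\bbQ)
\]
with residue $c_1(\Lambda)$ along $Y^\circ_{T_1}$.

Let $W\to V\times\calU$ be the $\Gm$-torsor of isomorphisms $\rho\cong\Lambda$, and let $W_y$ be the open subset where $y\neq0$.
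The divisor $\{y=0\}\subseteq W$ is smooth.
It is the scheme-theoretic preimage both of $Y^\circ_{T_1}$ and, under $(u,y)\colon W\to\calU\times\bbA^1$, of $\calU\times\{0\}$.
Residues commute with these pullbacks.
Hence $c(\varphi(u,y))$ and $\xi$ have the same residue, and their difference extends from $W_y$ to $W$.
By Proposition \ref{prop:rational}(1) there are $l\geq1$, a matrix $F$ on $W$, and a matrix $G$ on $X_{T_1}\setminus Y_{T_1}$ with
\[
c\bigl(\varphi(u,y)^l\bigr)=c(FG)\quad\text{on }W_y .
\]

Applied to $F$ and $GFG^{-1}$, Proposition \ref{prop:rational}(2) shows that some power $F^n$ commutes with $G$ in $[W_y,\SL_2]$.
Replacing $(F,G,l)$ by $(F^n,G^n,nl)$, we may assume that the classes of $F$ and $G$ commute.
A second application gives an admissible $n$ such that $\varphi(u,y)^{ln}$ is homotopic to $F^nG^n$.
Put
\[
g=ln,\qquad F'=\widehat\delta(u,1)F^n,\qquad G'=G^n .
\]
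By Lemma \ref{lem:powers}(2), the matrix $F'G'\,\widehat\delta(u,y^g)^{-1}$ is null-homotopic on $W_y$.
By Proposition \ref{prop:extension} it equals $\calM(\zeta/y^b)$ for a morphism $\calM\colon\bbA^r\to\SL_2$, an integer $b\geq0$, and some $\zeta\in\calO(W)^r$.
Taking first columns, we obtain the identity
\begin{equation}\label{eq:key}
\calM(\zeta/y^b)\,\delta(u,y^g)=F'G'e_1\quad\text{on }W_y .
\end{equation}
We emphasize that $F'$ is regular on all of $W$, and that $G'$ comes from $X_{T_1}\setminus Y_{T_1}$.

Now apply Proposition \ref{prop:deformation} to $\calM$, $b$, and $g$.
Take $K$ so large that $G_0=y^KG'e_1$ is regular on $X_{T_1}$ and divisible by $y$.
Then $G_0$ has zero set $Y_{T_1}$.
We obtain $\omega$ and $H$.
Since $\calL$ generates $\Pic(\calJ)$, we have $\omega^*\rho\cong\calL^\nu$ for some $\nu$, and so $W\times_\calU\calJ\cong W_\nu$.
Pull back $H$ along the morphism $W_\nu\to B$ given by the projection to $\calJ$ and the functions $y$ and $\zeta$.
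Put $H'=(F')^{-1}H$.
This pair has the stated zero set.
By \eqref{eq:key}, the pairs $H'|_{\lambda=0}$ and $G_0$ agree where $y\neq0$, and hence everywhere.
\end{proof}

\subsection{Clearing the poles}

We are now ready to substitute for $\lambda$.

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
Choose $\kappa\geq1$ such that $y^\kappa$ lies in the ideal generated by $G_0$ and in the ideal generated by $H'$.
Write $y^\kappa=u'\cdot H'$ for a row $u'$ of functions.

Let $\Lambda_1,\Lambda_2$ be the two pullbacks of $\Lambda$ to $\tZ_{T_1\times_ZT_1}$.
Let $T\to T_1\times_ZT_1$ be the Weil restriction of the scheme of isomorphisms $\Lambda_2^{D\nu}\cong\Lambda_1$.
It is affine.
By Lemma \ref{lem:family}(1), for every $n\geq 1$ there is a section $t_n\colon Z\to T$ which pulls $\Lambda_2$ back to $L^n$ and $\Lambda_1$ back to $L^{nD\nu}$.

We use $\sigma$ on the first factor and $\vartheta$ on the second.
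Together with the universal isomorphism, they define a morphism $Y^\circ_T\to W_\nu$ over the first copy of $X^\circ_{T_1}$.
Since $W_\nu\to X^\circ_{T_1}$ is smooth and $Y^\circ_T$ is affine, this extends to a morphism
\[
Y_T^{\circ(\kappa+1)}\to W_\nu\quad\text{over }X^\circ_{T_1}.
\]
Line bundles extend, uniquely up to isomorphism, along nilpotent thickenings of affine schemes.
Let $\Lambda'$ be the extension of $\Lambda_2^{24D}$ to $\tZ_T^{(\kappa+1)}$.
Then $\calL^{24}$ and $\Lambda'$ have isomorphic pullbacks to $Y_T^{\circ(\kappa+1)}$, and we fix an isomorphism.

The pullbacks of $H'$ and $u'$ are now finite sums $\sum_iH_i\lambda^i$ and $\sum_iu_i\lambda^i$.
The components of $H_i$ and $u_i$ lie in the graded module
\[
\bigoplus_{j\in\bbZ}H^0\bigl(\tZ_T^{(\kappa+1)},(\Lambda')^{-i}(j)\bigr),
\]
and $H_0$ is the image of $G_0$.
Choose $C_0\geq0$ such that only degrees $j\geq-C_0$ occur in them, and put $C_1=C_0+(\kappa+1)d$.
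These constants have been fixed before $n$.
We now choose $n$ so large that $n'=24Dn$ satisfies
\begin{equation}\label{eq:large}
n'-C_0>\kappa C_1 .
\end{equation}

Pull everything back along $t_n$, and write $S=\calO(Y^{\circ(\kappa+1)})$.
The pair $G_0$ becomes an element of $A^2$ with components in $A_+$, and $y^\kappa\in(G_0)$.
The bundle $\Lambda'$ becomes isomorphic to $L^{n'}$.
Substitute the tautological section of $L^{n'}$ for $\lambda$.
This raises the degrees in $H_i$ and $u_i$ by $in'$.
We obtain a pair $\overline{G}$ and a row $\overline{u}$ over $S$ with the following properties.
\begin{enumerate}
\item[(a)] The pair $\overline{G}$ has no zero on $Y^\circ$, because the substituted section has none.
\item[(b)] The difference $\overline{G}-G_0$ involves only degrees $\geq n'-C_0$.
\item[(c)] We have $\overline{u}\cdot\overline{G}=y^\kappa$, and $\overline{u}$ involves only degrees $\geq-C_0$.
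\end{enumerate}
By \eqref{eq:large} we have $n'-C_0\geq(\kappa+1)d$.
So (b) and Lemma \ref{lem:graded} show that $\overline{G}$ lifts to a pair $G_1\in A^2$ congruent to $G_0$ modulo $A_+^{n'-C_0}$.
This pair vanishes on $Z$, and
\begin{equation}\label{eq:first}
y^\kappa\in(G_1)+A_+^{n'-C_0}.
\end{equation}
For $\eta\in A_+^{C_1}$, the row $\eta\overline{u}$ has entries in $A/(y^{\kappa+1})$, again by Lemma \ref{lem:graded}.
Thus (c) gives
\begin{equation}\label{eq:second}
y^\kappa A_+^{C_1}\subseteq(G_1)+(y^{\kappa+1}).
\end{equation}

Let $\fp$ be a minimal prime over $(G_1)$.
If $y\in\fp$, then $V(\fp)\subseteq Z$ by (a).
Suppose that $y\notin\fp$, and let $\mathfrak{n}$ be the image of $A_+$ in the domain $A/\fp$.
It is non-zero, since it contains $y$.
Cancelling $y^\kappa$ in \eqref{eq:second} gives $\mathfrak{n}^{C_1}\subseteq(y)$.
Together with \eqref{eq:first} and \eqref{eq:large}, this yields
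\[
\mathfrak{n}^{\kappa C_1}\subseteq(y^\kappa)\subseteq\mathfrak{n}^{n'-C_0}\subseteq\mathfrak{n}\cdot\mathfrak{n}^{\kappa C_1}.
\]
By Nakayama's lemma, $\mathfrak{n}$ is the unit ideal.
Hence $V(\fp)$ does not meet $Z$.

We have shown that every irreducible component of $V(G_1)$ is contained in $Z$ or disjoint from $Z$.
The two components of $G_1$ are the required functions.
\end{proof}

\section{Set-theoretic complete intersections}\label{sec:stci}

\subsection{Codimension two}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $I\subseteq R=k[x_1,\ldots,x_n]$ be a local complete intersection of height two.
By \cite[Tag 07M5]{Stacks}, there are an \'etale $R$-algebra $R'$ with $R'/IR'=R/I$ and a projective $R'$-module $P$ which lifts $I/I^2$.
Lift $P\to I/I^2$ to a map $s\colon P\to IR'$.
We may replace $R'$ by its localization at any element of $1+IR'$.
In this way we arrange that $P$ has rank two and that $s$ is surjective.

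The Koszul complex of $s$ is a resolution of $R'/IR'$.
Hence $1-[P]+[\det P]\in K_0(R')$ is the image of $[R/I]\in K_0(R)$.
The class $[R/I]$ has rank zero and $K_0(R)=\bbZ$, so it vanishes.

We may therefore apply Theorem \ref{thm:bundle} to the smooth affine scheme $\Spec R'$ and the bundle $N=P^\vee$.
Pull the two functions back along the section $s$ of $N$.
We obtain $f_1,f_2\in R'$ whose zero set is the disjoint union of $V(IR')$ and another closed set.
After one more localization, $\sqrt{(f_1,f_2)}=\sqrt{IR'}$.

The ideal $(f_1,f_2)$ contains $I^jR'$ for some $j$, and $R/I^{2j}\cong R'/I^{2j}R'$.
So there is an ideal $J\subseteq R$ containing $I^j$ with $JR'=(f_1,f_2)$.
It satisfies $\sqrt{J}=\sqrt{I}$ and
\[
J/J^2\cong(f_1,f_2)/(f_1,f_2)^2 .
\]
Thus $J$ is a local complete intersection of height two, and $J/J^2$ is free.
In particular, $J$ has projective dimension one, and
\[
\Ext^1_R(J,R)\cong\Hom\bigl(\det(J/J^2),R/J\bigr)
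\]
is cyclic.
By Serre's lemma \cite{Serre}, a generator defines an extension $0\to R\to P'\to J\to0$ with $P'$ projective of rank two.
The module $P'$ is free by the Quillen--Suslin theorem \cite{Quillen,Suslin76}.
Hence $J$ is generated by two elements.
\end{proof}

\subsection{Higher codimension}

The same argument applies in any codimension when the conormal module splits suitably.

\begin{corollary}\label{cor:higher}
Let $I\subseteq R=k[x_1,\ldots,x_n]$ be a local complete intersection of height $c\geq 2$.
Suppose that $I/I^2\cong L_1\oplus\cdots\oplus L_{c-1}\oplus R/I$ with invertible modules $L_i$.
Then $I$ is a set-theoretic complete intersection.
\end{corollary}

\begin{proof}
As above, pass to an \'etale neighborhood $\Spec R'$ of $V(I)$ to which the $L_i$ extend, and on which $I$ is generated by sections $s_i$ of $L_i^\vee$ and a function $t_0$.
Each bundle $L_i^\vee\oplus\calO$ satisfies the hypothesis of Theorem \ref{thm:bundle}.
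After localizing, we can thus replace $(s_1,t_0)$ by a pair of functions $(f_1,t_1)$ with the same zero set.
We then replace $(s_2,t_1)$ by $(f_2,t_2)$, and so on.
This produces $c$ functions with zero set $V(IR')$.
As in the previous proof, they determine an ideal $J\subseteq R$ with $\sqrt{J}=\sqrt{I}$ such that $J/J^2$ is free of rank $c$.
By Boraty\'nski's theorem \cite{Boratynski}, such an ideal is a set-theoretic complete intersection.
\end{proof}

\begin{remark}
The restriction to rank two in Theorem \ref{thm:bundle} enters through the affineness of $X\setminus Y$, which lets us represent the class $\xi$ by a matrix, and through the $(2\times2)$-determinants of Section \ref{sec:deformation}.
For a bundle of rank $c$, the analogue of $Y$ has codimension $c-1$, and its complement is not affine when $c\geq3$.
We do not know whether the theorem holds for all such bundles.
The hypothesis that $k$ is not formally real is used only in Proposition \ref{prop:rational} and Lemma \ref{lem:powers}.
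\end{remark}

\end{document}
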